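\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\CC{{\mathbf C}}
\def\RR{{\mathbf R}}
\def\QQ{{\mathbf Q}}
\def\ZZ{{\mathbf Z}}
\def\Aff{{\mathbf A}}
\def\Ga{\Gamma}
\def\ga{\gamma}
\def\La{\Lambda}
\def\la{\lambda}
\def\vfi{\varphi}
\def\eps{\varepsilon}
\def\Tr{{\rm Tr}}
\def\Char{{\rm Char}}
\def\Ad{{\rm Ad}}
\def\tG{\widetilde G}
\def\tT{\widetilde T}
\def\tGa{\widetilde\Gamma}
\def\gg{\mathfrak g}
\def\mm{\mathfrak m}

\begin{document}

\title[Characters of anisotropic groups]{Character rigidity without isotropy:\\ simple algebraic groups over large fields}
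\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be a large field, for instance a local, henselian or real closed field, and let $G$ be a quasi-simple algebraic group over $k$, isotropic or not. We show that every normalized central function of positive type on the abstract group $G(k)$ is a convex combination of a continuous one and of one supported by the center. Continuity refers to the \'etale-open topology on the simply connected cover of $G$. There is no restriction on the type of $G$ or on the characteristic, and the result holds for all open subgroups of $G(k)$.

For an anisotropic group over a henselian real-valued field, and for the group of integral points over a henselian local domain, every character either vanishes off the center or is trivial on a congruence subgroup. It follows that $G(k)$ is character rigid for every quasi-simple group $G$ over every local field.
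\end{abstract}
\maketitle

\section{Introduction}

Let $\Ga$ be a group, considered without topology. A function $\vfi\colon\Ga\to\CC$ is of positive type if all the matrices $(\vfi(g_j^{-1}g_i))_{i,j}$ are positive semi-definite. The functions of this kind which are invariant under conjugation describe the representations of $\Ga$ in finite von Neumann algebras.

\begin{definition}
A \textbf{trace} on $\Ga$ is a conjugation-invariant function $\vfi$ of positive type with $\vfi(e)=1$. The extreme points of the convex set of traces are the \textbf{characters} of $\Ga$; they form a set $\Char(\Ga)$.
\end{definition}

The normalized trace of a finite dimensional irreducible unitary representation is a character, which we call finite dimensional. If $\chi$ belongs to the dual $\widehat{Z(\Ga)}$ of the center of $\Ga$, its extension by zero $\widetilde\chi$ is a trace. One says that $\Ga$ is \textbf{character rigid} when every character has one of these two forms. This is an operator algebraic strengthening of the normal subgroup theorems of Tits and Margulis, and it also controls the stabilizers of measure preserving actions. For lattices and arithmetic groups, see \cite{Bek07,CP,BH,BBHP,DGGHL} and, on the side of actions, \cite{MY}; for other linear groups, see \cite{PT,BF,LL}.

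Let $G$ be a connected semi-simple group over an infinite field $k$. Assume that $G$ is \textbf{quasi-simple over $k$}, that is, has no connected normal $k$-subgroup other than $\{e\}$ and $G$. Extending work of Kirillov, Ov\v{c}innikov and Peterson--Thom, Bekka \cite{Bek} proved that a character of $G(k)$ either vanishes off the center or is trivial on the subgroup $G(k)^+$ generated by the unipotent radicals of the parabolic $k$-subgroups. As he points out, this says nothing when $G$ is anisotropic, since $G(k)^+$ is then trivial. His proof, like those in \cite{PT,BF,LL}, rests on Fourier analysis on unipotent subgroups. An anisotropic group has no root subgroups over $k$, and $G(k)$ may have many normal subgroups and many finite dimensional representations.

We remove the isotropy assumption for all large fields. Following Pop \cite{Pop96}, $k$ is \textbf{large} if every smooth $k$-curve with a rational point has infinitely many of them. Local fields, henselian valued fields, real closed fields, the field of totally real algebraic numbers, and fraction fields of henselian local domains such as $\CC((x,y))$ are large \cite{Pop96,Pop10}.

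For a $k$-variety $Y$, the sets $f(X(k))$, where $f\colon X\to Y$ is an \'etale $k$-morphism, form a basis of the \textbf{\'etale-open topology} on $Y(k)$, introduced in \cite{JTWY}. It is the usual topology when $k$ is a local field other than $\CC$, a real closed field, or a henselian valued field which is not separably closed.

Let $\iota\colon\tG\to G$ be the simply connected cover. For a subgroup $\Ga$ of $G(k)$, we set
$$\tGa=\{x\in\tG(k)\mid\iota(x)\in\Ga\}.$$
Once a topology on $\tG(k)$ is chosen, we say that $\Ga$ is \textbf{open} if $\tGa$ is a neighbourhood of $e$, and that a map $\vfi$ defined on $\Ga$ is \textbf{continuous} if $\vfi\circ\iota$ is continuous on $\tGa$. Of course, $G(k)$ itself is open.

\begin{thmx}\label{ThA}
Let $k$ be a large field, $G$ a quasi-simple group over $k$, and $\Ga$ a subgroup of $G(k)$ which is open for the \'etale-open topology. Every trace on $\Ga$ is a convex combination of a continuous trace and of a trace which vanishes outside $Z(\Ga)$. In particular,
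$$\Char(\Ga)=\{\text{continuous characters}\}\ \sqcup\ \{\widetilde\chi\mid\chi\in\widehat{Z(\Ga)}\}.$$
\end{thmx}

Thus, up to the finite center, the regular representation is the only source of discontinuity. Over a henselian ring, continuity can be improved to a congruence property. Let $R$ be a henselian local domain which is not a field, and let $k$ be its fraction field. The non-zero ideals of $R$ are a basis of neighbourhoods of $0$ for a field topology on $k$, the \textbf{$R$-adic topology}. Fix $k$-embeddings of $\tG$ and $G$ in special linear groups. For a non-zero ideal $I$ of $R$, let
$$\tG(I)=\{x\in\tG(k)\mid \text{the entries of }x-1\text{ lie in }I\}$$
be the corresponding congruence subgroup. A subset of $G(k)$ is \textbf{bounded} if all its matrix entries lie in $a^{-1}R$ for some $a\in R\setminus\{0\}$.

\begin{thmx}\label{ThB}
Let $R$ and $k$ be as above, $G$ a quasi-simple group over $k$, and $\Ga$ a subgroup of $G(k)$ which is open for the $R$-adic topology.
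\begin{itemize}
\item[(i)] The conclusions of Theorem~\ref{ThA} hold for the $R$-adic topology.
\item[(ii)] If $\Ga$ is bounded, then every character of $\Ga$ is either of the form $\widetilde\chi$ or equal to $1$ on $\iota(\tG(I))$ for some non-zero ideal $I$.
\end{itemize}
\end{thmx}

\begin{remark}
Item (ii) covers two basic cases. The first is the group of $R$-points of $G$, for instance $SL_2(\ZZ_p[[t]])$ or $SO_n(\RR[[x,y]])$. For elementary groups $EL_n$ of large enough rank over Noetherian rings, the characters were determined by Lavi and Levit \cite{LL}; here no rank or finiteness condition is needed. The second is the whole group $G(k)$, when $G$ is anisotropic and $k$ is henselian for a non-trivial real valuation. Indeed, $G(k)$ is then bounded, by the theorem of Bruhat, Tits and Rousseau \cite[Theorem 1.1]{Pra}.
\end{remark}

For isotropic groups over a local field, every character is one dimensional or of the form $\widetilde\chi$ \cite[Corollary D]{Bek}. We can now treat all groups over such a field. No measurability is assumed in the next statement.

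\begin{corx}\label{CorC}
Let $G$ be a quasi-simple group over a local field $k$.
\begin{itemize}
\item[(i)] As abstract groups, $G(k)$ and all its compact open subgroups are character rigid.
\item[(ii)] Assume that $G$ is simply connected or that $k$ has characteristic $0$. The characters of a compact open subgroup $\Ga$ of $G(k)$ are the $\widetilde\chi$ and the normalized traces of the continuous irreducible representations of $\Ga$.
\end{itemize}
\end{corx}

Item (ii) applies, for example, to $SL_1(D)$ for a central division algebra $D$ over $k$, and to $SL_2(\ZZ_p)$ and $SL_2({\mathbf F}_q[[t]])$. For factor representations and ergodic actions, our results take the following form.

\begin{corx}\label{CorD}
Assume that $G$ has trivial center.
\begin{itemize}
\item[(i)] Let $\Ga$ be as in Theorem~\ref{ThA} or Theorem~\ref{ThB}, and let $\pi\colon\Ga\to U(M)$ be a homomorphism whose image generates a finite factor $M$. Then either $\pi$ is continuous for $\Vert\cdot\Vert_2$, or $\pi$ extends to an isomorphism from the group von Neumann algebra $L(\Ga)$ onto $M$. If $\Ga$ is uncountable and $M$ has separable predual, then $\pi$ is continuous.
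\item[(ii)] Let $\Ga$ be as in Theorem~\ref{ThB}.ii and countable. An ergodic probability measure preserving action of $\Ga$ is either essentially free or trivial on some $\iota(\tG(I))$.
\end{itemize}
\end{corx}

In the proofs, a maximal torus takes over the role of the unipotent subgroups. If a trace does not vanish off the center, it is non-zero at some regular semi-simple element $g$. The conjugacy class of $g$ is transversal to the maximal torus $T$ through $g$. By Hensel's lemma, every element of a whole congruence subgroup can therefore be pushed into this class by an element of $T$. So the congruence subgroup is uniformly correlated with an \emph{abelian} von Neumann algebra, and Popa's intertwining argument \cite{Popa} forces it to have a part of type I. A variant of van der Waerden's continuity argument \cite{vdW} shows that a smaller congruence subgroup acts trivially on this part. A general large field has no congruence subgroups, but its ultrapowers contain $k((t))$, and this turns out to be enough.

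\begin{remark}
(i) Continuous characters need not be finite dimensional. For instance, the regular character of $SO_3(\RR)$ pulls back to a continuous character of $SO_3(\RR((t)))=SO_3(\RR[[t]])$. We do not list the continuous characters over a general large field.

(ii) Theorem~\ref{ThA} implies a zero-one law: for every character $\vfi$ of $G(k)$, the supremum of $|\vfi|$ off the center is $0$ or $1$. This statement makes sense over any infinite field. Our method does not reach fields which are not large, such as $\QQ$ or $\QQ(t)$.
\end{remark}

Section~\ref{S2} contains the two facts about traces that we need, and Section~\ref{S3} the input from algebraic groups. The theorems are proved in Section~\ref{S4} and the corollaries in Section~\ref{S5}.

\section{Two preliminary results on traces}\label{S2}

By a tracial algebra $(M,\tau)$, we mean a von Neumann algebra with a faithful normal tracial state. It acts by left multiplication on $L^2(M)$, its completion for $\Vert x\Vert_2=\tau(x^*x)^{1/2}$. Every trace on a group $\Ga$ can be written as $\vfi=\tau\circ\pi$, for a tracial algebra $(M,\tau)$ and a homomorphism $\pi\colon\Ga\to U(M)$ with $\pi(\Ga)''=M$. We call $(M,\tau,\pi)$ the \textbf{GNS-triple} of $\vfi$. It is unique up to isomorphism, and $\vfi$ is a character if and only if $M$ is a factor. The function
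$$\ell(g)=\Vert\pi(g)-1\Vert_2=(2-2\,{\rm Re}\,\vfi(g))^{1/2}$$
is symmetric, subadditive and conjugation-invariant, and $|\vfi(gh)-\vfi(g)|\le\ell(h)$. So, for a translation-invariant topology, $\vfi$ is continuous as soon as it is continuous at $e$.

For a group $\La$ and $n\geq1$, let $\La[n]$ be the intersection of the kernels of all homomorphisms $\La\to U(n)$. The proof of the next proposition is a special case of Popa's intertwining technique \cite[\S2]{Popa}.

\begin{proposition}\label{Intertwining}
Let $(M,\tau)$ be a tracial algebra, $A$ an abelian von Neumann subalgebra, and $\pi\colon\La\to U(M)$ a homomorphism. Assume that there is $c>0$ with the following property: for every $\la\in\La$, there exists $a\in U(A)$ with $|\tau(\pi(\la)a)|\ge c$. Then, for some $n\ge1$, the group $\pi(\La[n])$ fixes a non-zero vector of $L^2(M)$.
\end{proposition}

\begin{proof}
Let $E_A\colon M\to A$ be the trace preserving conditional expectation and $e_A$ the orthogonal projection of $L^2(M)$ onto $L^2(A)$. Let $B$ be the commutant of the right action of $A$ on $L^2(M)$. It contains $M$ and $e_A$, and it carries a faithful normal semi-finite trace $\Tr$ with $\Tr(xe_Ay)=\tau(xy)$ for $x,y\in M$; see \cite[Appendix F]{BO}. Being the commutant of an abelian algebra, $B$ is of type I.

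For $u=\pi(\la)$ and $a$ as in the statement, we have
$$\Tr(ue_Au^*e_A)=\Vert E_A(u)\Vert_2^2\ge|\tau(E_A(u)a)|^2=|\tau(ua)|^2\ge c^2.$$
Let $b$ be the element of minimal norm in the closed convex hull of $\{ue_Au^*\mid u\in\pi(\La)\}$ in $L^2(B,\Tr)$. Then $b$ is positive and commutes with $\pi(\La)$. It is non-zero, since $\Tr(be_A)\ge c^2$. For small $\delta>0$, the spectral projection $p$ of $b$ for the interval $[\delta,\infty)$ is thus non-zero, has finite trace, and commutes with $\pi(\La)$.

The algebra $pBp$ is finite and of type I. Hence it has a non-zero central projection $q$ with $qBq\cong M_n(C(X))$, for some $n$ and some compact space $X$. The map $\la\mapsto\pi(\la)q$ is a homomorphism to the unitary group of $qBq$. Evaluating at the points of $X$, we see that $\pi(\la)q=q$ for all $\la\in\La[n]$.
\end{proof}

Let $G$ be a connected semi-simple group. An element $g$ of $G$ is \textbf{regular semi-simple} if it lies in a maximal torus $T$ and $\alpha(g)\ne1$ for every root $\alpha$ of $T$. These elements form a dense open subvariety $G_{\rm rs}$, defined over the ground field. Our second result shows that they detect all non-central values of a trace.

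\begin{lemma}\label{Regular}
Let $G$ be quasi-simple over a field $k$, and let $\Ga$ be a Zariski dense subgroup of $G(k)$. A trace on $\Ga$ which vanishes on $\Ga\cap G_{\rm rs}$ vanishes outside $Z(\Ga)$.
\end{lemma}

\begin{proof}
Let $\vfi$ be a trace with GNS-triple $(M,\tau,\pi)$, and assume that $\vfi(y)\neq0$ for a non-central $y\in\Ga$. For $m\ge1$, define $F_m\colon G^{2m}\to G$ by
$$F_m(x_1,\dots,x_{2m})=\prod_{i=1}^{m}(x_{2i-1}\,y\,x_{2i-1}^{-1})(x_{2i}\,y^{-1}x_{2i}^{-1}).$$
The image of $F_1$ contains $e$, and is symmetric, conjugation-invariant and different from $\{e\}$. By \cite[Proposition 2.2]{Bor}, it generates a connected normal $k$-subgroup, which is the image of some $F_m$. This subgroup is $G$. So $Y=F_m^{-1}(G\setminus G_{\rm rs})$ is a proper closed subset of $G^{2m}$.

Let $w$ be the element of minimal norm in the closed convex hull of $\{\pi(\ga y\ga^{-1})\mid\ga\in\Ga\}$ in $L^2(M)$. It lies in the unit ball of the center of $M$, and $\tau(w)=\vfi(y)$. Hence $\eta:=\tau((ww^*)^m)>0$. Choose a finite convex combination
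$$v=\sum_jc_j\,\pi(\delta_jy\delta_j^{-1}),\qquad\delta_j\in\Ga,$$
with $\Vert v-w\Vert_2<\eta/2m$. By Zariski density, there is $(\ga_1,\dots,\ga_{2m})\in\Ga^{2m}$ such that none of the finitely many tuples $(\ga_1\delta_{j_1},\dots,\ga_{2m}\delta_{j_{2m}})$ lies in $Y$.

Set $v_i=\pi(\ga_i)v\pi(\ga_i)^*$. Then $\Vert v_i\Vert\le1$ and $\Vert v_i-w\Vert_2<\eta/2m$, so that
$$|\tau(v_1v_2^*\cdots v_{2m-1}v_{2m}^*)-\eta|<\eta.$$
Thus $\tau(v_1v_2^*\cdots v_{2m-1}v_{2m}^*)\neq0$. But this number is a convex combination of the values $\vfi(F_m(\ga_1\delta_{j_1},\dots,\ga_{2m}\delta_{j_{2m}}))$. So $\vfi$ does not vanish on $\Ga\cap G_{\rm rs}$.
\end{proof}

\section{Some facts about algebraic groups over henselian rings}\label{S3}

Let $G$ be a non-trivial connected semi-simple group of dimension $d$ over a field $K$. Conjugation lifts to an action $(g,x)\mapsto g(x)$ of $G$ on $\tG$, defined over $K$, with $\iota(g(x))=g\,\iota(x)g^{-1}$. We write $[x,y]=xyx^{-1}y^{-1}$.

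\begin{lemma}\label{Smooth}
\begin{itemize}
\item[(i)] Let $g\in G_{\rm rs}(K)$. Let $T$ be the maximal torus containing $g$ and $\tT$ the maximal torus of $\tG$ above $T$. Both are defined over $K$, and the morphism
$$\tG\times\tT\to\tG,\qquad(x,s)\mapsto x\,g(x)^{-1}s$$
is smooth at $(e,e)$.
\item[(ii)] Let $\Delta$ be a Zariski dense subgroup of $\tG(K)$ and $h\in\Delta\cap\tG_{\rm rs}$. There are $\Delta$-conjugates $h_1,\dots,h_d$ of $h$ such that the morphism
$$f_h\colon\tG^d\to\tG,\qquad(x_1,\dots,x_d)\mapsto[x_1,h_1]\cdots[x_d,h_d]$$
is smooth at $(e,\dots,e)$.
\end{itemize}
\end{lemma}

\begin{proof}
The torus $T$ is the connected centralizer of $g$, so $T$ and $\tT$ are defined over $K$; see \cite[\S9 and \S22]{Bor}. It remains to check that two differentials are surjective, and this can be done over an algebraic closure of $K$. Let $\gg$ be the Lie algebra of $\tG$.

(i) We have $\gg={\rm Lie}(\tT)\oplus\bigoplus_\alpha\gg_\alpha$. The element $g$ acts trivially on ${\rm Lie}(\tT)$ and by $\alpha(g)\ne1$ on $\gg_\alpha$. Hence the differential $(X,S)\mapsto X-g(X)+S$ is onto.

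(ii) In the same way, $V=(1-\Ad h)\gg$ is the sum of the root spaces for the maximal torus containing $h$. By density, the span $W$ of the spaces $\Ad(u)V$, $u\in\Delta$, is $\tG$-invariant, and hence is an ideal of $\gg$. It contains all root spaces, so it contains the lines $[\gg_\alpha,\gg_{-\alpha}]$, which are spanned by the differentials of the coroots. As $\tG$ is simply connected, the coroots generate the cocharacter lattice. Therefore $W=\gg$, in every characteristic. Choose $u_1,\dots,u_d\in\Delta$ with $\sum_i\Ad(u_i)V=\gg$, and set $h_i=u_ihu_i^{-1}$. The differential of $f_h$ is $(X_i)\mapsto\sum_i(1-\Ad h_i)X_i$, which is onto.
\end{proof}

For the rest of this section, $K$ is the fraction field of a henselian local domain $R$ with maximal ideal $\mm\ne0$. Sets of $K$-points carry the $R$-adic topology. The groups $\tG(I)$ are a basis of neighbourhoods of $e$ in $\tG(K)$. We recall the proof of the implicit function theorem in this setting (compare \cite{Pop10,JWY}).

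\begin{lemma}\label{Implicit}
Let $f\colon X\to Y$ be a morphism of $K$-varieties which is smooth at $x\in X(K)$. Then $f$ maps every neighbourhood of $x$ in $X(K)$ onto a neighbourhood of $f(x)$ in $Y(K)$. Moreover, every open subgroup of $\tG(K)$ is Zariski dense.
\end{lemma}

\begin{proof}
The first claim is local. So we may assume that $Y\subset\Aff^p$, that
$$X=\{(y,w)\in Y\times\Aff^q\mid F(y,w)=0\},\qquad F=(F_1,\dots,F_r),$$
that $f$ is the first projection, that $x=(0,0)$, and that $(\partial F_i/\partial w_j)_{i,j\le r}$ is invertible at $x$. Setting $w_{r+1}=\dots=w_q=0$ and multiplying $F$ by a constant matrix, we reduce to the case where $q=r$ and every monomial of $F(y,w)-w$ either involves some $y_i$ or has degree at least $2$ in $w$.

Choose $c\in R\setminus\{0\}$ which multiplies all coefficients of $F$ into $\mm$. Let $a\in cR\setminus\{0\}$, and let $y\in Y(K)$ have its coordinates in $a^2R$. The polynomial map $u\mapsto a^{-1}F(y,au)$ has coefficients in $R$ and is the identity modulo $\mm$. As $R$ is henselian, it has a zero $u\in\mm^r$. So $y$ has a preimage $(y,w)$ with $w\in(aR)^r$, which proves the first claim.

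Apply this to an \'etale map from a Zariski neighbourhood of $e$ in $\tG$ to $\Aff^d$. Since $R$ is infinite, non-empty open subsets of $K^d$ are Zariski dense, and the second claim follows.
\end{proof}

The next statement is a uniform version, in our setting, of van der Waerden's continuity theorem \cite{vdW}.

\begin{proposition}\label{vdW}
Let $\La$ be an open subgroup of $\tG(K)$. For every $n\ge1$, the subgroup $\La[n]$ contains a congruence subgroup $\tG(I)$.
\end{proposition}

\begin{proof}
Choose $r$ such that, among any $r$ elements of $U(n)$, two are at distance less than $1/2d$ in operator norm. As $\La$ is Zariski dense, we can find $\la_1,\dots,\la_r\in\La$ such that $h_{ij}=\la_i\la_j^{-1}$ is regular semi-simple for all $i\neq j$. By Lemmas~\ref{Smooth}.ii and~\ref{Implicit}, there is a non-zero ideal $I$ with
$$\tG(I)\subset f_{h_{ij}}(\La^d)\qquad\text{for all }i\ne j.$$

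Let $\rho\colon\La\to U(n)$ be a homomorphism. For some $i\neq j$, we have $\Vert\rho(h_{ij})-1\Vert<1/2d$. Every $\la\in\tG(I)$ is a product of $2d$ conjugates in $\La$ of $h_{ij}^{\pm1}$, so $\Vert\rho(\la)-1\Vert<1$. A subgroup of $U(n)$ contained in the open ball of radius $1$ around the identity is trivial. Hence $\tG(I)\subset\ker\rho$.
\end{proof}

\section{Proofs of Theorems~\ref{ThA} and~\ref{ThB}}\label{S4}

\subsection{The main step}
Both theorems will be deduced from the following result. We keep $R$, $K$ and $G$ as in Section~\ref{S3}.

Let $H$ be a subgroup of $G(K)$ which is open for the $R$-adic topology, and let $(M,\tau,\pi)$ be the GNS-triple of a trace on $H$. For a non-zero ideal $I$ with $\tG(I)\subset\widetilde H$, let $P_I$ be the orthogonal projection onto the vectors of $L^2(M)$ fixed by $\pi(\iota(\tG(I)))$. It commutes with $M'$, so it belongs to $M$. The $P_I$ increase as $I$ decreases, and we set
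$$P=\sup_IP_I.$$

\begin{proposition}\label{Main}
The projection $P$ is central in $M$, and
$$\tau((1-P)\pi(g))=0\qquad\text{for all }g\in H\cap G_{\rm rs}.$$
\end{proposition}

\begin{proof}
Every $h\in H$ acts on $\tG(K)$ by a homeomorphism. So $h(\tG(I))$ contains some $\tG(J)$, and $\pi(h)P_I\pi(h)^*\le P_J$. It follows that $P$ is central.

Assume, by contradiction, that $\tau((1-P)\pi(g))\ne0$ for some $g\in H\cap G_{\rm rs}$. Let $M_0=(1-P)M$, with its normalized trace $\tau_0$, and let $\pi_0=(1-P)\pi$. Then $c:=|\tau_0(\pi_0(g))|>0$. Let $T$ be the maximal torus containing $g$, and let $A$ be the abelian von Neumann subalgebra of $M_0$ generated by $\pi_0(T(K)\cap H)$.

By Lemmas~\ref{Smooth}.i and~\ref{Implicit}, there is a congruence subgroup $\La\subset\widetilde H$ such that every $\la\in\La$ can be written as
$$\la=x\,g(x)^{-1}s\qquad\text{with }x\in\widetilde H\text{ and }s\in\tT(K)\cap\widetilde H.$$
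Applying $\iota$, we obtain
$$\iota(\la)\cdot\big(\iota(s)^{-1}g\big)=\iota(x)\,g\,\iota(x)^{-1}.$$
The unitary $a=\pi_0(\iota(s)^{-1}g)$ belongs to $A$, and this identity gives
$$|\tau_0(\pi_0(\iota(\la))\,a)|=|\tau_0(\pi_0(g))|=c.$$

Proposition~\ref{Intertwining} therefore applies to $\pi_0\circ\iota\colon\La\to U(M_0)$. It yields a non-zero vector of $L^2(M_0)=(1-P)L^2(M)$ which is fixed by $\La[n]$ for some $n$. By Proposition~\ref{vdW}, this vector is fixed by some $\tG(I)$, and so lies in the range of $P$. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{ThA}}
We use two standard properties of a large field $k$, both from \cite[Proposition 1.1]{Pop96}:
\begin{itemize}
\item[(L1)] a smooth connected $k$-variety with a $k$-point has a Zariski dense set of $k$-points;
\item[(L2)] $k$ is existentially closed in $k((t))$; equivalently, $k((t))$ embeds over $k$ in an ultrapower of $k$.
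\end{itemize}

Since $\Ga$ is open, there are an affine $k$-variety $X$, an \'etale morphism $q\colon X\to\tG$ and $x_0\in X(k)$ such that $q(x_0)=e$ and $q(X(k))\subset\tGa$. By (L1), every neighbourhood of $e$ in $\tG(k)$ is Zariski dense. In particular, $\tGa$ and $\Ga$ are Zariski dense, and $Z(\Ga)=\Ga\cap Z(G)$ is finite.

Let $\vfi$ be a trace on $\Ga$.

\medskip
$\bullet$ {\it First step.} We remove the part of $\vfi$ which is supported by the center.

Consider the functions $\psi$ of positive type on $\Ga$ which vanish outside $Z(\Ga)$ and are such that $\vfi-\psi$ is of positive type. They form a non-empty compact set, so we may choose one with $\psi(e)$ maximal. If $\psi=\vfi$, there is nothing to prove. Otherwise, we replace $\vfi$ by the normalization of $\vfi-\psi$. We may thus assume that
\begin{itemize}
\item[$(*)$] if $\psi$ and $\vfi-\psi$ are of positive type and $\psi$ vanishes outside $Z(\Ga)$, then $\psi=0$.
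\end{itemize}
We have to show that $\vfi$ is continuous.

\medskip
$\bullet$ {\it Second step.} Set $R=k[[t]]$ and $K=k((t))$. We claim that $\vfi$ extends to a trace on the subgroup $H$ of $G(K)$ generated by $\Ga$ and $\iota(\tG(tR))$.

By (L2), we may view $K$ as a subfield of an ultrapower $k^{\mathcal U}$. Then $G(k^{\mathcal U})$ is the ultrapower of $G(k)$ and contains the ultrapower $\Ga^{\mathcal U}$. The formula
$$\vfi^{\mathcal U}((g_i)_i)=\lim_{i\to\mathcal U}\vfi(g_i)$$
defines a trace on $\Ga^{\mathcal U}$ which extends $\vfi$. An element $\la$ of $\tG(tR)$ is an $R$-point of $\tG$ which reduces to $e$ modulo $t$. Since $q$ is \'etale, $\la$ lifts to an $R$-point of $X$ which reduces to $x_0$. Hence $\la\in q(X(k^{\mathcal U}))\subset\tGa^{\mathcal U}$. So $H\subset\Ga^{\mathcal U}$, and the claim follows.

The group $H$ is open for the $R$-adic topology. Let $(M,\tau,\pi)$ be the GNS-triple of $\vfi^{\mathcal U}|_H$, and let $P$ be the projection of Proposition~\ref{Main}.

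\medskip
$\bullet$ {\it Third step.} We claim that $P=1$.

For $g\in\Ga$, set $\psi(g)=\tau((1-P)\pi(g))$. As $P$ is central, $\psi$ and $\vfi-\psi$ are conjugation-invariant functions of positive type on $\Ga$. By Proposition~\ref{Main}, $\psi$ vanishes on $\Ga\cap G_{\rm rs}$. By Lemma~\ref{Regular}, it vanishes outside $Z(\Ga)$. Now $(*)$ gives $\tau(1-P)=\psi(e)=0$.

\medskip
$\bullet$ {\it Fourth step.} Let $\eps>0$, and let $\ell=(2-2\,{\rm Re}\,\vfi)^{1/2}$. We claim that there is $h\in\tGa\cap\tG_{\rm rs}$ with $\ell(\iota(h))<\eps$.

By the third step, there is an ideal $I=t^nR$, $n\geq 1$, with $\Vert1-P_I\Vert_2<\eps/2$. For $\la\in\tG(I)$, we have $(\pi(\iota(\la))-1)P_I=0$, and therefore
$$\Vert\pi(\iota(\la))-1\Vert_2\le2\Vert1-P_I\Vert_2<\eps.$$
Since $\tG(I)$ is Zariski dense, we can choose $\la$ regular semi-simple. Write $\la=(h_i)_i$ with $h_i\in\tGa$. Then $h_i$ is regular semi-simple and $\ell(\iota(h_i))<\eps$ for $\mathcal U$-almost every $i$.

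\medskip
$\bullet$ {\it Fifth step.} We claim that $\vfi$ is continuous.

Let $\eps$ and $h$ be as in the fourth step, and let $f_h$ be given by Lemma~\ref{Smooth}.ii, applied over $k$ with $\Delta=\tGa$. Every element of $f_h(\tGa^d)$ is a product of $2d$ conjugates in $\tGa$ of $h^{\pm1}$. So $\ell\circ\iota<2d\eps$ on $f_h(\tGa^d)$.

The morphism $f_h\circ q^d\colon X^d\to\tG$ is smooth at the $k$-point $(x_0,\dots,x_0)$. Its restriction to a suitable locally closed $k$-subvariety through this point is therefore \'etale. Hence $f_h(\tGa^d)$ is a neighbourhood of $e$ for the \'etale-open topology. As $\eps$ is arbitrary, $\vfi\circ\iota$ is continuous at $e$, and so everywhere. This proves the first statement.

\medskip
$\bullet$ {\it Sixth step.} We deduce the description of $\Char(\Ga)$.

By the first statement, a character is continuous or vanishes outside $Z(\Ga)$. In the second case it equals some $\widetilde\chi$, because $Z(\Ga)$ acts by scalars in a factor representation.

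Next, a continuous function of positive type which vanishes outside $Z(\Ga)$ is zero, since neighbourhoods of $e$ are Zariski dense. In particular, no $\widetilde\chi$ is continuous. Suppose that $\widetilde\chi$ is a proper convex combination of two traces. By the first statement and the last remark, the continuous parts of these traces vanish. So both are supported by $Z(\Ga)$, where they must equal $\chi$. Thus $\widetilde\chi$ is a character. \qed

\subsection{Proof of Theorem~\ref{ThB}}
Here $K=k$ and we take $H=\Ga$, which is Zariski dense by Lemma~\ref{Implicit}. Let $\vfi$ be a trace on $\Ga$ with GNS-triple $(M,\tau,\pi)$.

(i) Write $\vfi=\vfi_1+\vfi_2$, where $\vfi_1(g)=\tau(P\pi(g))$ and $\vfi_2(g)=\tau((1-P)\pi(g))$. By Proposition~\ref{Main} and Lemma~\ref{Regular}, $\vfi_2$ vanishes outside $Z(\Ga)$. For $g\in\iota(\tG(I))$, we have
$$|\vfi_1(g)-\vfi_1(e)|\le2\tau(P-P_I),$$
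and the right hand side tends to $0$ as $I$ decreases. So $\vfi_1$ is continuous. The description of $\Char(\Ga)$ follows as in the sixth step above.

(ii) We first show that, for a bounded group $\Ga$ and a non-zero ideal $I$, the subgroup
$$N_I=\bigcap_{g\in\Ga}g(\tG(I))$$
is open in $\tG(k)$. The entries of $g(x)-1$ are regular functions on $G\times\tG$ which vanish on $G\times\{e\}$. So they are linear combinations of the entries of $x-1$, with regular functions as coefficients. These coefficients are bounded on $\Ga\times\tG(R)$. Hence $N_I$ contains $\tG(aI)$ for some $a\in R\setminus\{0\}$.

Let now $\vfi$ be a character which is not of the form $\widetilde\chi$. By the proof of (i), $P\neq0$, so $P_I\ne0$ for some $I$ with $\tG(I)\subset\tGa$. The subgroup $\iota(N_I)$ is normal in $\Ga$. The projection onto its fixed vectors in $L^2(M)$ is therefore central in $M$, and it dominates $P_I$. As $M$ is a factor, this projection is $1$. So $\vfi=1$ on $\iota(N_I)$, which contains $\iota(\tG(aI))$. \qed

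\section{Proofs of the corollaries}\label{S5}

\subsection{Proof of Corollary~\ref{CorC}}
If $G$ is isotropic, then $G(k)$ is character rigid by \cite[Corollary D]{Bek}. If $G$ is anisotropic, then $G(k)$ is compact. So it suffices to consider a compact open subgroup $\Ga$ of $G(k)$; this excludes $k=\CC$. Let $\vfi$ be a character of $\Ga$ which is not of the form $\widetilde\chi$, with GNS-triple $(M,\tau,\pi)$.

Then $\vfi\circ\iota$ is continuous for the usual topology. This follows from Theorem~\ref{ThA} if $k=\RR$, and from Theorem~\ref{ThB}, applied to the valuation ring, otherwise. Under the assumptions of (ii), the map $\iota\colon\tG(k)\to G(k)$ is open. So $\vfi$ is continuous on the compact group $\Ga$, and (ii) follows from the Peter--Weyl theorem.

It remains to prove (i) for a non-archimedean field $k$. By Theorem~\ref{ThB}.ii, $\pi$ is trivial on some $\iota(\tG(I))$. As $\iota$ is a central isogeny, the commutator map of $\tG$ descends to a $k$-morphism $\kappa\colon G\times G\to\tG$, with $\iota(\kappa(g,h))=[g,h]$ and $\kappa(e,h)=e$. By compactness, $\Ga$ has an open subgroup $\Ga_0$ with $\kappa(\Ga_0\times\Ga)\subset\tG(I)$. Then $\pi(\Ga_0)$ is central in the factor $M$, so it consists of scalars. Since $\Ga_0$ has finite index in $\Ga$, the algebra $M$ is finite dimensional. \qed

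\subsection{Proof of Corollary~\ref{CorD}}
(i) Let $\tau$ be the trace of $M$. The character $\tau\circ\pi$ is continuous or equal to $\delta_e$. In the first case, $\pi$ is continuous for $\Vert\cdot\Vert_2$. In the second, uniqueness of the GNS-triple gives the isomorphism $L(\Ga)\to M$. The second case cannot occur if $\Ga$ is uncountable and $L^2(M)$ is separable.

(ii) Let $\Ga\curvearrowright(X,\mu)$ be an ergodic action which is not essentially free. The function
$$\vfi(g)=\mu(\{x\in X\mid gx=x\})$$
is a trace different from $\delta_e$. It is the matrix coefficient of the vector $(\delta_x)_{x}$ in the representation of $\Ga$ on $\int_X^\oplus\ell^2(\Ga x)\,d\mu(x)$. By the proof of Theorem~\ref{ThB}.i, we have $P_I\neq0$ for some $I$. So this representation has a non-zero vector fixed by the normal subgroup $N=\iota(N_I)$.

Consequently, for $x$ in a set of positive measure, $\Ga x$ contains a finite $N$-orbit. Since $N$ is normal, the cardinality of $Nx$ is a $\Ga$-invariant function of $x$. By ergodicity, it is almost everywhere equal to an integer $n$. The action of $N_I$ on such an orbit gives a homomorphism to the permutation matrices in $U(n)$. So $N_I[n]$ acts trivially on almost all of $X$. As $N_I$ is open, $N_I[n]$ contains a congruence subgroup, by Proposition~\ref{vdW}. \qed

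\end{document}
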